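\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand{\sect}[1]{\bigskip\begin{center}{\Large\bf #1}\end{center}}
\newcommand{\done}{\hfill$\Box$\par}
\begin{document}

\title{Ranks of Elliptic Curves Twisted by Shifted Primes\\ and Shifted Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with no rational point of order $2$, or with full rational $2$-torsion and no rational cyclic $4$-isogeny, and let $a\ne0$ be an integer. We prove that for almost all primes $p$ the quadratic twist $E^{p+a}$ has $2^\infty$-Selmer corank at most $2$, hence corank $1$ when its root number is $-1$. For almost all norms $n$ from a given number field, for instance $n=x^2+y^2$, we prove that $E^{n+a}$ has corank $0$ or $1$ according to its root number. These sets of twists have density zero in general, and are defined by additive conditions. The results follow from a theorem which transfers upper bounds for Selmer statistics from all integers to sifted sets. Together with the recently announced $2$-converse theorem and leading term formula, they give the conjecture of Birch and Swinnerton-Dyer for almost all twists by shifted norms and almost all odd twists by shifted primes. In particular $p-1$ is then a congruent number for at least half of all primes.
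\end{abstract}

\sect{I. Introduction and Statement of Main Results}

Let $E:\ y^2=x^3+Ax+B$ be an elliptic curve over $\Q$, and let $E^d:\ y^2=x^3+Ad^2x+Bd^3$ be its quadratic twists. Two classical examples, both with complex multiplication, are
$$y^2=x^3-d^2x,\qquad\qquad y^2=x^3+2^4d^3. \eqno(1.1)$$
The first has positive rank exactly when $d$ is a congruent number. The conjecture of Birch and Swinnerton-Dyer (B-SD) and Goldfeld's conjecture [Gol] lead one to expect that a typical twist has rank $0$ if its root number $w(E^d)$ is $+1$, and rank $1$ if $w(E^d)=-1$.

In 1997 Zhao [Zhao] bounded from below the $2$-adic valuations of the central $L$-values in the first family. Qiu and Zhang [Qi-Zh] extended his method to quartic and cubic twists. The method compares all $2^n$ twists by divisors of a product of $n$ primes, and uses the fact that the sum of their characters is a product of $n$ non-units. When the bound is attained the $L$-value is non-zero, and the theorem of Coates and Wiles [Co-Wi] gives the rank part of B-SD.

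In 2017 Smith found the distribution of the $2^\infty$-Selmer groups in a quadratic twist family, going far beyond Heath-Brown's work on $2$-Selmer groups [HB1]. In its final form [Smi1, Smi2] his work shows that $100\%$ of all twists have Selmer corank at most $1$. Converse theorems, proved for CM curves in corank $0$ by Burungale and Tian [BT1] and announced in general by OpenAI [OA1], turn this into a statement about $L$-series.

Smith's bound for the number of exceptions up to $X$ is $X\exp(-c\sqrt{\log\log\log X})$, so it gives nothing for a set of size $X/(\log X)^\kappa$. His method varies the prime factors of $d$ independently. It has been adapted to sparse sets defined by conditions on those factors (see [Ko-Pa] for class groups), but a condition such as ``$d+1$ is prime'' is destroyed when one prime factor of $d$ is changed. In this paper we treat sparse sets of this additive kind. We know of no earlier density one theorem on ranks along such sets.

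For $k\ge1$ let $r_k(d)$ be the largest $r$ such that $\Sel_{2^\infty}(E^d/\Q)$ contains $(\Z/2^k)^r$, and let $r_\infty(d)=\lim_k r_k(d)$ be the corank. Then $\operatorname{rank}E^d(\Q)\le r_\infty(d)$, and by Monsky [Mon]
$$(-1)^{r_\infty(d)}=w(E^d).\eqno(1.2)$$
We use the following hypothesis. It holds for almost all elliptic curves over $\Q$, and for both families (1.1).

\medskip
\noindent{\bf (H)}\quad Either $E(\Q)[2]=0$, or $E(\Q)[2]\cong(\Z/2)^2$ and $E$ has no cyclic $4$-isogeny over $\Q$.
\medskip

(A) Fix an integer $a\neq0$. ``Almost all'' elements of a set of positive integers means all outside a subset of relative density zero.

\head{Theorem 1.1.} {\it Assume {\rm (H)}. For almost all primes $p$ we have $r_\infty(p+a)\le2$. In particular, for almost all primes $p$,
$$\operatorname{rank}E^{p+a}(\Q)\le 2,\qquad\text{and}\qquad w(E^{p+a})=-1\ \Longrightarrow\ r_\infty(p+a)=1.$$}

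For a number field $F$ let $\mathcal N_F$ be the set of positive integers which are norms of algebraic integers of $F$. For $F=\Q(\sqrt{-1})$ these are the sums of two squares.

\head{Theorem 1.2.} {\it Assume {\rm (H)}. For almost all $n\in\mathcal N_F$ we have
$$r_\infty(n+a)=\begin{cases}0&\text{if }w(E^{n+a})=+1,\\ 1&\text{if }w(E^{n+a})=-1.\end{cases}$$}

The preprints [OA1, OA2] announce the following statement. We use it only in Theorem 1.3(ii).

\medskip
\noindent{\bf (OA)}\quad If an elliptic curve over $\Q$ has $2^\infty$-Selmer corank $r\le1$, then its rank and analytic rank equal $r$, its Tate--Shafarevich group is finite, and the B-SD formula holds for it.

\head{Theorem 1.3.} {\it Assume {\rm (H)}.

{\rm (i)} Let $E$ have complex multiplication. For almost all $n\in\mathcal N_F$, if $w(E^{n+a})=+1$ then $L(E^{n+a},1)\ne0$.

{\rm (ii)} Assume {\rm (OA)}. The full B-SD conjecture holds for $E^{n+a}$ for almost all $n\in\mathcal N_F$. For almost all primes $p$, if $w(E^{p+a})=-1$ then $E^{p+a}$ has rank $1$ and satisfies the full B-SD conjecture. The primes $p$ for which $p-1$ is a congruent number have lower density at least $1/2$.}

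\medskip
The value $1/2$ is the expected one.

\medskip
(B) These theorems come from a result on general sifted sets. Fix $G\in\Z[T]$ of degree $g\ge1$ with $G(0)\ne0$. For each prime $q$ let $\Omega_q$ be a set of $g_q\le g$ {\it non-zero} roots of $G$ modulo $q$. Put
$$S(X,z)=\{1\le d\le X:\ d\bmod q\notin\Omega_q\text{ for all }q\le z\},\qquad V(z)=\prod_{q\le z}\Bigl(1-\frac{g_q}q\Bigr).$$

\head{Theorem 1.4.} {\it Assume {\rm (H)} and let $r\ge2$. There is $C=C(g,r)$ such that for all large $u$, with $z=X^{1/u}$,
$$\limsup_{X\to\infty}\frac{\#\{d\in S(X,z):\ r_\infty(d)\ge r\}}{X\,V(z)}\ \ll_{E,G,r}\ \frac{(\log u)^C}{u^{r(r-1)/2}}.$$}

This in turn follows from Smith's theorem and a transference theorem which holds for every curve. Let $\delta_{k,r}$ be the upper density, among all positive integers, of the $d$ with $r_k(d)\ge r$ or $r_1(d)>k$.

\head{Theorem 1.5.} {\it Let $E/\Q$ be any elliptic curve and let $r,j\ge1$. For all large $k$, with $u=2^{k+2}k^6$ and $z=X^{1/u}$,
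$$\limsup_{X\to\infty}\frac{\#\{d\in S(X,z):\ r_k(d)\ge r\}}{X\,V(z)}\ \ll_{E,G,j}\ k^{7g}\bigl(\delta_{k,r}+2^{-jk}\bigr).$$}

We do {\it not} prove that almost all even twists by shifted primes have rank $0$. That case lies exactly on the boundary of Theorem 1.4. Among the $d\le X$ for which $d-a$ has no prime factor below $X^{1/u}$, the theorem bounds the proportion of corank at least $2$ by $(\log u)^C/u$, while the shifted primes make up a proportion of order $1/u$. Twists by the primes themselves are outside the method, since we need $0\notin\Omega_q$.

The idea of the proof is as follows. Write $d=mx_1\cdots x_{k+2}$ with small primes $x_i$. The twisting character is a product of factors congruent to $1$ modulo $2$, as in [Zhao, Qi-Zh]. We deduce that, once the Legendre symbols of the $x_i$ at the primes of $m$ are fixed, the $2^k$-Selmer group is essentially determined by a few quantities, each independent of one of the $x_i$. Their number is bounded independently of $m$. The Cauchy--Schwarz inequality removes these quantities and leaves a sieve problem of dimension about $2^k$.

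Relations among Selmer groups along a cube of twists are due to Smith [Smi1], and the corresponding group ring congruences are central in [OA1, BT2]. The scheme of transference by a sieve majorant is that of Green and Tao [Gr-Ta], and splitting off small primes follows K\'atai [Kat]. Cylinder intersections, and their use for functions of low degree, come from communication complexity [BNS, Ha-Go].

\sect{II. Congruences for Selmer Groups on a Grid of Twists}

We need the following result. Let $P(j|n)$ be the probability that a random alternating $n\times n$ matrix over $\F_2$ has a kernel of dimension $j$, and put $P(j|\infty)=\lim_n\frac12\bigl(P(j|2n)+P(j|2n+1)\bigr)$.

\head{Proposition A} ([Smi1, Part I, Theorem 1.5]). {\it Assume {\rm (H)} and let $j_1\ge j_2\ge\cdots\ge 0$ be integers. The non-zero integers $d$ with $r_k(d)=j_k$ for all $k$ have density $P(j_1|\infty)\prod_{k\ge1}P(j_{k+1}|j_k)$.}

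\head{Lemma 2.1.} {\it Assume {\rm (H)}. For $r\ge2$ we have $\delta_{k,r}\ll_r2^{-kr(r-1)/2}$.}

\head{Proof.} Put $b_j=j(j-1)/2$. The space $\F_2^n$ has fewer than $4\cdot2^{j(n-j)}$ subspaces of dimension $j$, and each lies in the kernel with probability $2^{-j(n-j)-b_j}$. So $P(j|n)\le4\cdot2^{-b_j}$ for $n\le\infty$, while $P(j|j)=2^{-b_j}$.

There are countably many sequences in Proposition A, and their masses add up to $1$. Hence the density attached to any set of sequences is its total mass. An initial segment $j_1\ge\dots\ge j_k\ge r$ in which $j$ occurs $t_j$ times has mass at most $\prod_{t_j>0}4\cdot2^{-t_jb_j}$. The $t_j$ with $j>r$ determine the segment, so these masses add up to at most
$$4\cdot2^{-kb_r}\prod_{j>r}\Bigl(1+4\sum_{t\ge1}2^{-t(b_j-b_r)}\Bigr)\ll2^{-kb_r}.$$
The sequences with $j_1>k$ have mass $O(2^{-b_{k+1}})$. Restricting to $d>0$ at most doubles the upper density.\done

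\medskip
From now on $k\ge2$ and $K=k+2$. Let $P=P_1\times\dots\times P_K$ be a product of finite non-empty sets. A {\it cylinder function} on $P$ is a function which is independent of at least one of the $K$ coordinates. A {\it cylinder intersection} is a common level set of a collection of cylinder functions. Equivalently, its indicator is $f_1\cdots f_K$ with $f_i:P\to\{0,1\}$ independent of $x_i$.

For $U\subset\{1,\dots,K\}$ let $\mathcal F_U$ be the set of functions $P\to\Z/2^k$ which depend only on the coordinates in $U$. For $j\ge 0$ put
$$\RR_j=\sum_U2^{\max(|U|-j,\,0)}\,\mathcal F_U .$$

\head{Lemma 2.2.} {\it {\rm (1)} $\RR_i\RR_j\subset\RR_{i+j}$.

{\rm (2)} An element of the ring $\RR_0$ is either a unit of $\RR_0$ or takes only even values.

{\rm (3)} If $\chi_i:P_i\to\{\pm1\}$, then $\prod_i\chi_i(x_i)\in\RR_0$. Every function of one coordinate lies in $\RR_1$.

{\rm (4)} Every element of $\RR_2$ is a sum of $K$ cylinder functions with values in $\Z/2^k$.}

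\head{Proof.} (1) follows from $|U\cup U'|\le|U|+|U'|$. For (2), an element $f\in\RR_0$ is constant modulo $2$, and $f^{2^k}=1$ if it is odd. For (3), expand $\prod_i\bigl(1+(\chi_i-1)\bigr)$. For (4), the term with $|U|=K$ has coefficient $2^k=0$.\done

\medskip
Let $N$ be the conductor of $E$. For a tuple $x$ of primes we write $mx$ for $mx_1\cdots x_K$.

\head{Proposition 2.3.} {\it Let $m,r\ge1$, and let $P_1,\dots,P_K$ be disjoint finite sets of primes not dividing $2Nm$. Suppose that for each $i$ and each prime $q\mid 2Nm$, all elements of $P_i$ have the same class in $\Q_q^\times/\Q_q^{\times2}$. Then there is a set $\mathcal W\subset P$ with the following properties.

{\rm (a)} $\mathcal W$ is a disjoint union of $2^{O(k^5)}$ cylinder intersections, with an absolute implied constant.

{\rm (b)} $\mathcal W$ contains every $x$ with $r_k(mx)\ge r$.

{\rm (c)} All but at most $2^{-k^2}|P|$ of the $x\in\mathcal W$ satisfy $r_k(mx)\ge r$ or $r_1(mx)>k$.}

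\head{Proof.} {\it Step 1: cocycles.} Let $\chi_x$ be the character of $\Q(\sqrt{x_1\cdots x_K})$. We identify $E^{mx}(\overline\Q)$ with $E^m(\overline\Q)$, the Galois action being multiplied by $\chi_x$. Consider the group of continuous cocycles with values in $E^{mx}[2^\infty]$ whose class is a Selmer class. The coboundaries form a divisible subgroup isomorphic to $(\Q_2/\Z_2)^2$, so the group is isomorphic to $(\Q_2/\Z_2)^2\oplus\Sel_{2^\infty}(E^{mx})$. Its $2^k$-torsion $Z(x)$ consists of the Selmer cocycles with values in $M=E^m[2^k]\cong(\Z/2^k)^2$. Thus
$$r_k(mx)\ge r\iff Z(x)\text{ contains }(\Z/2^k)^{r+2},\qquad \dim_{\F_2}Z(x)[2]=r_1(mx)+2.\eqno(2.1)$$

{\it Step 2: linear equations.} At an odd prime of good reduction the Selmer condition says that the cocycle vanishes on inertia. Let $\Sigma$ consist of $\infty$, the primes dividing $2Nm$, and the primes in the $P_i$. Choose a finite Galois group $\Gamma$ over $\Q$, unramified outside $\Sigma$, through which the action on $M$, all $\chi_x$, and all elements of all $Z(x)$ factor.

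For $y\in P_i$ fix a Frobenius element $\phi_y$ and a lift $\tau_y$ of a generator of tame inertia in one decomposition group. Wild inertia at $y$ acts trivially on $M$ and is a pro-$y$ group, so cocycles vanish on it. Hence a cocycle on the decomposition group is determined by its values at $\tau_y$ and $\phi_y$.

Take as unknowns a function $c:\Gamma\to M$ and a vector $v\in M^K$. Impose the following equations.
\begin{itemize}
\item $c(\sigma\sigma')=c(\sigma)+\chi_x(\sigma)\,\sigma c(\sigma')$ for all $\sigma,\sigma'\in\Gamma$.
\item The Selmer conditions at $\infty$ and at $q\mid2Nm$. At these places the restriction of $\chi_x$ does not depend on $x$. So $c$ is required to lie in a fixed subgroup of $M^\Gamma$, and every such subgroup is cut out by linear equations over $\Z/2^k$.
\item $c(\tau_y)=\mathbf 1_{x_i=y}\,v_i$ for all $i$ and all $y\in P_i$.
\end{itemize}
Put $t_i=c(\phi_{x_i})=\sum_{y\in P_i}\mathbf 1_{x_i=y}\,c(\phi_y)$. By Lemma 2.2(3), all this can be written as
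$$\mathbf A(x)c+\mathbf B(x)v=0,\qquad t=\mathbf C(x)c,\eqno(2.2)$$
where $\mathbf A$ has entries in $\RR_0$, and $\mathbf B,\mathbf C$ have entries in $\RR_1$.

The remaining Selmer condition, at the prime $x_i$, says that $(v_i,t_i)$ lies in a subgroup $L_i(x)\subset M^2$. This subgroup depends only on $x_i$ and on the restriction of $\chi_x$ to the decomposition group. So it is one of two subgroups $L^\pm(x_i)$, the sign being $\prod_{l\ne i}(x_l/x_i)$. The group $Z(x)$ is isomorphic to the group of solutions of (2.2) with $(v_i,t_i)\in L_i(x)$ for all $i$.

{\it Step 3: few unknowns.} By Lemma 2.2(2), invertible row and column operations over $\RR_0$ bring $\mathbf A$ to block diagonal form, with one identity block and one block $\mathbf A'$ whose entries take even values. The entries of $\mathbf B$ and $\mathbf C$ stay in $\RR_1$. Let $n_0$ be the number of columns of $\mathbf A'$.

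For every $x$, the solutions of (2.2) with $v=0$ and $2c=0$ form an $\F_2$-space of dimension $n_0$. Those with $t=0$ belong to $Z(x)$, so $r_1(mx)+2\ge n_0-2K$. If $n_0>2K+k+2$ we may therefore take $\mathcal W=P$. Otherwise (2.2) becomes
$$c_1=-\mathbf B_1v,\qquad \mathbf A'c_2+\mathbf B_2v=0,\qquad t=\mathbf C_2c_2-\mathbf C_1\mathbf B_1v.\eqno(2.3)$$
This is a system in the $n_1=n_0+2K=O(k)$ unknowns $(c_2,v)$, with coefficients in $\RR_2$.

{\it Step 4: few equations.} Replace the equations $\mathbf A'c_2+\mathbf B_2v=0$ by $kn_1+k^2$ random linear combinations of them, with independent uniform constant coefficients in $\Z/2^k$. For given $x$, a vector which is not a solution satisfies one combination with probability at most $1/2$. There are $2^{kn_1}$ vectors, so the set of solutions changes with probability at most $2^{-k^2}$. Fix combinations for which it changes for at most $2^{-k^2}|P|$ values of $x$.

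Let $Z'(x)\supset Z(x)$ be the group defined by the new equations and the conditions $(v_i,t_i)\in L_i(x)$. Let $\mathcal W$ be the set of $x$ for which $Z'(x)$ contains $(\Z/2^k)^{r+2}$. Then (b) and (c) follow from (2.1).

The group $Z'(x)$ is determined by the values at $x$ of $O(k^3)$ elements of $\RR_2$, the symbols $(x_l/x_i)$, and the subgroups $L^\pm(x_i)$. By Lemma 2.2(4), the first are determined by $O(k^4)$ cylinder functions with $2^k$ values each. The symbols and the subgroups are cylinder functions because $K\ge3$, and $M^2$ has at most $2^{16k}$ subgroups. So $\mathcal W$ is a union of some of the $2^{O(k^5)}$ common level sets of these functions. This proves (a).\done

\sect{III. Selmer Groups of Twists by Sifted Integers}

We need the following standard results. As usual $\omega(l)$ is the number of prime factors of $l$.

\head{Proposition B} ([Fr-Iw, Theorem 6.9 and its corollaries]). {\it For each prime $q\le z$ remove $\rho_q\le\min(D,q-1)$ residue classes from the integers in $[1,Y]$, and put $\Pi=\prod_{q\le z}(1-\rho_q/q)$. If $z\le Y$, the number of integers left is $\ll_DY\Pi$. If all $\rho_q\le q/2$ and $s\ge18D+1$, this number is, with absolute constants,
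$$Y\Pi\,\bigl(1+O(e^{O(D)-s})\bigr)+O\Bigl(\sum_{l\le z^s}D^{\omega(l)}\Bigr).$$}

\head{Proposition C} ([Iw-Ko, Theorem 7.13] and [HB2]). {\it For complex numbers $a_n$,
$$\sum_{\chi}\Bigl|\sum_{n\le Y}a_n\chi(n)\Bigr|^2\le(Y+U^2)\sum|a_n|^2,\qquad
\sum_{b\le U}\Bigl|\sum_{n\le Y}a_n\Bigl(\frac nb\Bigr)\Bigr|^2\ll_\varepsilon(UY)^\varepsilon(U+Y)\sum|a_n|^2 .$$
In the first inequality $\chi$ runs over primitive characters of conductor at most $U$. In the second, $b$ and $n$ are odd and square-free.}

\medskip
Throughout this section $k$ is large and fixed, and $X\to\infty$. Implied constants may depend on $E$ and $G$, and depend on $k$ only when indicated. The terms $o(1)$ may depend on $k$. The letter $q$ denotes a prime, and $\EE$ an average. Put
$$R=2^K,\quad u=Rk^6,\quad z=X^{1/u},\quad Q=e^u,\quad n=\lceil e^{3k^6}\rceil,\quad Q_0=n^{3K},\quad \LL=\log X.$$
Then $\log Q_0\asymp k^7$ and $2(gR+1)<Q_0<Q$. Let $\rad_z(d)$ be the product of the primes $q\le z$ dividing $d$.

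Put $A_i=\bigl((g+1)R+10\bigr)e^{(i-1)k^2}$. A {\it short interval} is an interval $(Y,(1+1/K)Y]$ with $Y$ a power of $1+1/K$. For $1\le i\le K$ let $I_i$ be the union of the short intervals contained in $(\LL^{A_i},\LL^{A_{i+1}}]$. The $I_i$ are disjoint, and $\sum_{q\in I_i}1/q=k^2+o(1)$. Call $d$ {\it regular} if

(i) $d$ has a prime factor in each $I_i$, and no repeated prime factor in any $I_i$;

(ii) $d$ has at most $k^2$ distinct prime factors greater than $z$;

(iii) $\rad_z(d)\le X^{1/2}$.

\head{Lemma 3.1.} {\it For fixed $j$ and large $k$, the number of irregular $d\in S(X,z)$ is $\ll_j XV(z)u^{-j}$.}

\head{Proof.} By Proposition B, the number of $d\in S(X,z)$ with no prime factor in $I_i$ is $\ll XV(z)e^{-k^2}$. The number of $d\le X$ with a repeated prime factor in some $I_i$ is $\ll X\LL^{-A_1}=o(XV(z))$.

For square-free $b\le X^{1/2}$, the number of multiples of $b$ in $S(X,z)$ is
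$$\ll\frac Xb\,V(z)\,(g+1)^{\omega(\rad_z(b))}.\eqno(3.1)$$
If (ii) fails, take for $b$ the product of the $l=\lfloor k^2/2\rfloor$ least prime factors of $d$ above $z$. Then $b\le X^{1/2}$, and the sum of $1/b$ over all possible $b$ is at most $(\log u+1)^l/l!\le e^{-k^2}$. Finally, expanding the power and using (3.1) gives
$$\sum_{d\in S(X,z)}\bigl(\log\rad_z(d)\bigr)^j\ll_jXV(z)(\log z)^j,$$
while $\log\rad_z(d)>\frac u2\log z$ if (iii) fails.\done

\head{Lemma 3.2.} {\it For $q\le z$ let $0\le\eta_q\le R$, and let $B_q$ be a set of non-zero classes modulo $q$ with $\rho_q=|B_q|+1\le\min(gR+1,q/2)$. Let $X^{9/10}\le H\le X$. Then
$$\frac1H\ {\sum_{m\le H}}^{\!\prime}\ \prod_{q\mid\rad_z(m)}\eta_q=\bigl(1+O(e^{-u/5})\bigr)\prod_{q\le z}\Bigl(1+\frac{\eta_q-\rho_q}q\Bigr),$$
where the sum is over the $m$ which satisfy {\rm (iii)} and lie in none of the classes in the $B_q$.}

\head{Proof.} Fix $b=\rad_z(m)\le X^{1/2}$ and sift $m/b$ by the primes $q\le z$ not dividing $b$. Proposition B with $s=u/4$ shows that the number of such $m$ is
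$$\bigl(1+O(e^{-u/5})\bigr)\frac Hb\prod_{q\le z,\ q\nmid b}\Bigl(1-\frac{\rho_q}q\Bigr).$$
Here the remainder $O_k(X^{1/3})$ has been absorbed, as $H/b\ge X^{2/5}$. Multiply by $H^{-1}\prod_{q\mid b}\eta_q$. The sum of the main terms over all $b\mid\prod_{q\le z}q$ is the product in the lemma. By Rankin's trick with $\beta=1/\log z$, the terms with $b>X^{1/2}$ make up a fraction of this sum which is at most
$$X^{-\beta/2}\prod_{q\le z}\Bigl(1+\frac{2R(q^\beta-1)}q\Bigr)\le e^{-u/2+O(R)}.$$
The lemma follows.\done

\head{Lemma 3.3.} {\it Fix $B\ge6$. All but $O(\LL^5)$ primitive characters $\chi$ of conductor at most $\Phi=\LL^{B/6}$ satisfy
$$\Bigl|\sum_{\log\LL<q\le z}\frac{\chi(q)}q\Bigr|\le\log B+O(1).$$}

\head{Proof.} The primes up to $t_0=(\log\Phi)^B$ contribute at most $\log B+o(1)$. Divide the others into $O(\LL)$ ranges $t<q\le\min(2t,z)$, with $t=2^it_0$, and let $S_t(\chi)$ be the corresponding sum. Since $\sum_t(\log t)^{-2}\ll1$, it suffices to show that $|S_t(\chi)|>(\log t)^{-2}$ for only $O(\LL^4)$ characters.

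Let $h=\lceil2\log\Phi/\log t\rceil$. Proposition C, applied to $S_t^h$, gives
$$\sum_\chi|S_t(\chi)|^{2h}\le2(2t)^h\,h!\,\Bigl(\sum_{t<q\le2t}q^{-2}\Bigr)^h\le2(2h)^h.$$
So there are at most $2\bigl(2h(\log t)^4\bigr)^h$ such characters. If $t\ge\Phi^2$ then $h=1$, and this is at most $4\LL^4$. Otherwise $h\le4\log\Phi/(B\log\log\Phi)$ and $2h(\log t)^4\le(\log\Phi)^6$, so it is at most $2\Phi^{24/B}=2\LL^4$.\done

\medskip
Choose short intervals $(Y_i,(1+1/K)Y_i]\subset I_i$. Let $P_i$ be the set of primes in the $i$-th one, $P=\prod P_i$, and $H=\lfloor X/(Y_1\cdots Y_K)\rfloor$. We call $\{1,\dots,H\}\times P$ a {\it box}. For $(m,x)$ in a box we have $mx\le3X$. The estimates below are uniform in the box. The total number of points of all boxes is at most
$$X\prod_{i}\Bigl(\sum_{q\in I_i}\frac2q\Bigr)\le(3k^2)^KX.\eqno(3.2)$$

Call $(m,x)$ {\it admissible} if $m$ satisfies (ii) and (iii), and for each $i$ every prime factor of $m$ in $I_i$ exceeds $x_i$. Then $x_i$ is the least prime factor of $mx$ in $I_i$. So $(m,x)\mapsto mx$ is injective on the admissible points of all the boxes together. Its image contains every regular $d\le X$.

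For fixed $m$ in a given box, the admissible $x$ form a product set. Partition each factor according to the square classes at the primes dividing $2Nm$, and apply Proposition 2.3 to each product of classes. Let $f(m,x)$ be the indicator of the union of the resulting sets $\mathcal W$. It vanishes at points which are not admissible.

For an odd prime $q$ and a prime $y$, put $\lambda_q(y)=(y/q)$ if $y\ne q$, and $\lambda_q(q)=1$. The {\it type} of $y$ with respect to $m$ is the tuple of the $\lambda_q(y)$ for odd $q\mid\rad_z(m)$. A {\it block} is a subset of $P$ obtained by prescribing the type of every coordinate. By (ii), the admissible part of a block is the union of $2^{O(k^3)}$ of the above products of classes. Therefore:
$$\text{on each block, $f(m,\cdot)$ is a sum of at most $J=2^{O(k^5)}$ indicators of cylinder intersections.}\eqno(3.3)$$

Define the sieve weights
$$\nu_q(d)=\Bigl(1-\frac{g_q}q\Bigr)^{-1}\mathbf 1_{d\bmod q\,\notin\,\Omega_q},\qquad\mu=\prod_{Q_0<q\le Q}\nu_q,\qquad\nu=\prod_{Q<q\le z}\nu_q .$$
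We have $\mu\le2^{O(k)}$ and $\nu\ll\LL^g$. We remove first $\nu$, and then $\mu$.

\head{Lemma 3.4.} {\it On every box, $\bigl|\EE_{m,x}\,f(m,x)\,\mu(mx)\,(\nu(mx)-1)\bigr|\le e^{-k^6/6}$.}

\head{Proof.} {\it Step 1: removing $f$.} Put $h=\mu(\nu-1)$. For $x,x'\in P$ and $\alpha\in\{0,1\}^K$, let $x_\alpha$ be the product of the $x_i$ with $\alpha_i=0$ and the $x_i'$ with $\alpha_i=1$. Fix $m$. For a block $\mathcal B$ put
$$\pi_{\mathcal B}=|\mathcal B|/|P|,\qquad\|h\|_{\mathcal B}^R=\EE_{x,x'\in\mathcal B}\prod_\alpha h(mx_\alpha)\ \ge0.$$
If $f_1\cdots f_K$ is the indicator of a cylinder intersection, then $|\EE_{x\in\mathcal B}\,f_1\cdots f_K\,h(mx)|\le\|h\|_{\mathcal B}$. Indeed, apply Cauchy--Schwarz $K$ times; the $i$-th application removes $f_i$ and doubles $x_i$.

The number $\mathcal M$ of blocks is at most the product of $R$ over the odd $q\mid\rad_z(m)$. By (3.3) and H\"older's inequality,
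$$|\EE_x fh|\le J\sum_{\mathcal B}\bigl(\pi_{\mathcal B}^2\|h\|_{\mathcal B}^R\bigr)^{1/R}\pi_{\mathcal B}^{1-2/R}\le J\Bigl(\mathcal M\sum_{\mathcal B}\pi_{\mathcal B}^2\|h\|_{\mathcal B}^R\Bigr)^{1/R}.$$
Put $\eta_2=1$, and $\eta_q=\prod_i\bigl(1+\lambda_q(x_i)\lambda_q(x_i')\bigr)\in\{0,R\}$ for odd $q$. The product of the $\eta_q$ over $q\mid\rad_z(m)$ vanishes unless $x$ and $x'$ lie in the same block. Averaging over $m$ and using concavity, we get
$$|\EE_{m,x}fh|\le J\bigl(\EE_{x,x'\in P}\,T(x,x')\bigr)^{1/R},\eqno(3.4)$$
where
$$T(x,x')=\EE_m\,\mathbf 1_{\rad_z(m)\le X^{1/2}}\prod_{q\mid\rad_z(m)}\eta_q\ \prod_\alpha h(mx_\alpha).$$

{\it Step 2: bad pairs.} For $\emptyset\ne U\subset\{1,\dots,K\}$ let $\chi_U$ be the primitive character of the field $\Q\bigl(\sqrt{\prod_{i\in U}x_ix_i'}\bigr)$. Its conductor is at most $\LL^{B/6}$ with $B=18KA_{K+1}$, and $\log B=O(k^3)$. Call $(x,x')$ {\it good} if $x_i\ne x_i'$ for all $i$ and no $\chi_U$ is an exception in Lemma 3.3.

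When $x_i\neq x_i'$ and $i\in U$, the character $\chi_U$ determines $\{x_i,x_i'\}$. Also $|P_i|\ge\LL^{A_1-1}$. So the proportion of pairs which are not good is $\ll_k\LL^{6-A_1}$. For every pair, $|T|\ll_k\LL^{gR}\,\EE_mR^{\omega(m)}\ll_k\LL^{(g+1)R}$. Hence these pairs contribute $o(1)$ to $\EE\,T$.

{\it Step 3: the sum over $m$.} Let $(x,x')$ be good. Expand
$$\prod_\alpha h(mx_\alpha)=\sum_{\mathcal E\subset\{0,1\}^K}(-1)^{|\mathcal E|}\prod_\alpha\mu(mx_\alpha)\prod_{\alpha\in\mathcal E}\nu(mx_\alpha).$$
Let $\mathcal E_q$ be empty for $q\le Q_0$, the whole cube for $Q_0<q\le Q$, and $\mathcal E$ for $q>Q$. Let $B_q$ be the set of $m\bmod q$ with $mx_\alpha\in\Omega_q$ for some $\alpha\in\mathcal E_q$. It does not contain $0$. By Lemma 3.2, the term of $T$ indexed by $\mathcal E$ is
$$(-1)^{|\mathcal E|}\bigl(1+O(e^{-u/5})\bigr)\,\Lambda(z)\prod_{q\le z}\gamma_q,$$
where
$$\Lambda(z)=\prod_{q\le z}\Bigl(1+\frac{\eta_q-1}q\Bigr),\qquad\gamma_q=\Bigl(1-\frac{g_q}q\Bigr)^{-|\mathcal E_q|}\Bigl(1-\frac{|B_q|}{q+\eta_q-1}\Bigr).$$
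The product of the $\gamma_q$ for $q\le Q$ is independent of $\mathcal E$ and is at most $e^{O(Rk)}$.

Call $q>Q$ {\it critical} if it divides some $x_\alpha$, or if for some $\alpha\ne\alpha'$ the class of $x_\alpha/x_{\alpha'}$ is a quotient of two elements of $\Omega_q$. If $q$ is not critical, then $|B_q|=g_q|\mathcal E|$ and $\log\gamma_q=O(R^2/q^2)$. If it is critical, then $\log\gamma_q=O(R/q)$. Let $\theta(z)$ be the sum of $1/q$ over the critical $q\le z$. Since $\sum_{\mathcal E}(-1)^{|\mathcal E|}=0$, there is a constant $C_1$ such that
$$|T|\le e^{O(Rk)}\,\Lambda(z)\,\Bigl(\exp\bigl(C_1e^{-u/5}+C_1R\,\theta(z)\bigr)-1\Bigr).\eqno(3.5)$$

{\it Step 4: the average over good pairs.} Put $y=\log\LL$. For odd $q$ different from the $x_i$ and $x_i'$ we have $\eta_q-1=\sum_{U\ne\emptyset}\chi_U(q)$. So Lemma 3.3 gives $\Lambda(z)\le e^{O(Rk^3)}\Lambda(y)$.

Every critical prime divides the integer
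$$\Delta=\prod_\alpha x_\alpha\prod_{\alpha\ne\alpha'}\operatorname{Res}_t\bigl(G(x_\alpha t),\,G(x_{\alpha'}t)\bigr).$$
The rational numbers $x_\alpha/x_{\alpha'}$ have height at least $Y_1$, so for large $X$ they are not quotients of roots of $G$. As $G(0)\neq 0$, it follows that $\Delta\ne0$. Since $\log|\Delta|\ll_ky$, we get $\theta(z)\le\theta(y)+o(1)$. Thus (3.5) gives
$$|T|\le e^{O(Rk^3)}\,\Psi,\qquad\Psi=\Lambda(y)\Bigl(\exp\bigl(2C_1e^{-u/5}+C_1R\,\theta(y)\bigr)-1\Bigr).$$

The function $\Psi$ is defined and non-negative for all pairs. It depends only on the $2K$ primes modulo $W=\prod_{q\le y}q$, and $W\le\LL^2\le Y_1^{1/5}$. By the Brun--Titchmarsh inequality, a class modulo $W$ contains at most $3|P_i|/\varphi(W)$ elements of $P_i$. So $\EE\,\Psi$ is at most $3^{2K}$ times the expectation of $\Psi$ for independent uniform units modulo $W$.

In that model different primes $q$ are independent, $\eta_q$ has mean $1$, and $q>Q$ is critical with probability $O(R^2/q)$. Hence $\Lambda(y)$ has mean $1$, and $\Lambda(y)e^{C_1R\theta(y)}$ has mean
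$$\prod_{Q<q\le y}\bigl(1+O(R^3/q^2)\bigr)=1+O(R^3/Q).$$
So $\Psi$ has mean $O(e^{-u/5})$ in the model. Altogether $\EE\,T\le e^{O(Rk^3)-Rk^6/5}+o(1)$. Since $J=e^{O(k^5)}$, the lemma follows from (3.4).\done

\medskip
Let $W_m$ be the product of the primes in $(Q_0,Q]$ which do not divide $m$. For $x_i$ uniform among the primes of $P_i$ of a given type, consider the $\ell^1$-distance between the law of $x_i\bmod W_m$ and the uniform law on $(\Z/W_m)^\times$. Let $\epsilon_i(m)$ be the average of this distance over the types, weighted by their frequencies in $P_i$.

\head{Lemma 3.5.} {\it $\EE_m\,\epsilon_i(m)=o(1)$.}

\head{Proof.} The number $\epsilon_i(m)$ is the $\ell^1$-distance between the joint law of (type, residue) and the product of the law of the type with the uniform law. By Cauchy--Schwarz and Plancherel's formula,
$$\epsilon_i(m)^2\le\sum_{\psi\ne1}\ \sum_{b}\Bigl|\EE_{x\in P_i}\,\psi(x)\prod_{q\mid b}\lambda_q(x)\Bigr|^2,$$
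where $\psi$ runs over characters modulo $W_m$ and $b$ over the odd divisors of $\rad_z(m)$. The inner average is $S_\psi(b)+O(\LL/|P_i|)$, where $S_\psi(b)=\EE_{x\in P_i}\psi(x)(x/b)$. At most $H/b$ values of $m$ are multiples of $b$. So it suffices to show that
$$\sum_{b\le X}\frac{|S_\psi(b)|^2}b=o(1)$$
for each of the $O_k(1)$ non-trivial primitive $\psi$ of conductor dividing $W_1$. Here $b$ is odd, square-free and prime to the conductor of $\psi$.

Write $Y=Y_i$, so that $\LL\le Y^{1/10}$ and $|P_i|\gg_kY/\log Y$. The character $\psi(\cdot)(\cdot/b)$ is not principal, so the terms with $b\le(\log Y)^4$ contribute $o(1)$ by the Siegel--Walfisz theorem. Divide the others into $O(\LL)$ ranges $U<b\le2U$.

If $U\le Y^{1/2}$, the first inequality of Proposition C bounds the contribution by $O_k(U^{-1}\log Y)$. If $Y^{1/2}<U\le Y^3$, the second bounds it by $O_k(Y^{-2/5})$. If $U>Y^3$, extend the sum to all odd $b$ and expand the square. For $x\ne x'$ the sum of $(xx'/b)$ over the odd $b$ in an interval is $O(Y^2)$, so the contribution is $\ll|P_i|^{-1}+Y^2/U\ll_kY^{-2/5}$. These bounds add up to $o(1)$.\done

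\head{Lemma 3.6.} {\it On every box, $\EE_{m,x}\,f(m,x)\mu(mx)\le\EE_{m,x}\,f(m,x)+e^{-k^6}$.}

\head{Proof.} Fix $m$. The value $\mu(mx)$ depends only on $x_1\cdots x_K\bmod W_m$. Let $\bar\mu(m)$ be its mean over $(\Z/W_m)^\times$. The mean of $\nu_q$ on $(\Z/q)^\times$ is at most $1$, so
$$\bar\mu(m)\le\beta(m):=\prod_{q\mid m,\ Q_0<q\le Q}\Bigl(1-\frac{g_q}q\Bigr)^{-1}.$$
Here $\beta(m)\ge1$, and $\EE_m\beta(m)\le\prod_{q>Q_0}(1+O(q^{-2}))=1+O(1/Q_0)$. Hence
$$\EE\, f\bar\mu\le\EE f+O(1/Q_0).\eqno(3.6)$$

Let $\mathcal C$ be a cylinder intersection in a block $\mathcal B=\prod\mathcal B_i$. Draw $n$ independent uniform samples from each $\mathcal B_i$. They give a point $x^{(\mathbf j)}\in\mathcal B$ for each $\mathbf j\in\{1,\dots,n\}^K$, and each of these points is uniform in $\mathcal B$. The set of $\mathbf j$ with $x^{(\mathbf j)}\in\mathcal C$ is a cylinder intersection. So $|\EE_{x\in\mathcal B}\mathbf 1_{\mathcal C}(x)(\mu(mx)-\bar\mu(m))|$ is at most the expectation of
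$$\Xi=\max_{\mathcal C'}\ \Bigl|n^{-K}\sum_{\mathbf j\in\mathcal C'}\bigl(\mu(mx^{(\mathbf j)})-\bar\mu(m)\bigr)\Bigr|\ \le\ 2^{O(k)},$$
where $\mathcal C'$ runs over the cylinder intersections in $\{1,\dots,n\}^K$. There are at most $2^{Kn^{K-1}}$ of these.

We change the law of the values $\mu(mx^{(\mathbf j)})$ twice. First, replace the $nK$ samples by independent uniform units modulo $W_m$. Averaged over the blocks with the weights $\pi_{\mathcal B}$, this costs at most $n\sum_i\epsilon_i(m)$ in total variation.

Now different primes $q\mid W_m$ are independent. For one such $q$, the $n^K$ events $mx^{(\mathbf j)}\in\Omega_q$ are pairwise independent, each of probability $g_q/(q-1)$. So two or more of them occur with probability $O(n^{2K}/q^2)$, and a given one occurs alone with probability $g_q/(q-1)+O(n^K/q^2)$. The same holds for fully independent events. Our second change is to make all these events independent, at a total cost of $O(n^{2K}/Q_0)$.

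After both changes the $\mu(mx^{(\mathbf j)})$ are independent with mean $\bar\mu(m)$. Hoeffding's inequality and the union bound show that $\Xi$ then has expectation at most $2^{O(k)}\sqrt{K/n}$. By (3.3) we conclude that
$$\bigl|\EE_{m,x}\,f\,(\mu-\bar\mu)\bigr|\le2^{O(k)}J\Bigl(\sqrt{K/n}+\frac{n^{2K}}{Q_0}+n\sum_i\EE_m\epsilon_i(m)\Bigr).$$
The lemma follows from (3.6), Lemma 3.5 and the choice of $n$ and $Q_0$.\done

\head{Proof of Theorem 1.5.} A regular $d\in S(X,z)$ with $r_k(d)\ge r$ equals $mx$ for a point of some box with $f(m,x)=1$, by Proposition 2.3(b). It satisfies $\mu(d)\nu(d)=V(Q_0)/V(z)$. By Lemmas 3.4 and 3.6 and by (3.2), the number of such $d$ is at most
$$\frac{V(z)}{V(Q_0)}\sum_{\text{boxes}}\ \sum_{m,x}f\mu\nu\ \le\ \frac{V(z)}{V(Q_0)}\Bigl(\sum_{\text{boxes}}\ \sum_{m,x}f\ +\ 2e^{-k^6/6}(3k^2)^KX\Bigr).$$
The map $(m,x)\mapsto mx\le 3X$ is injective on the support of $f$. So Proposition 2.3(c) gives
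$$\sum_{\text{boxes}}\ \sum_{m,x}f\ \le\ \bigl(3\delta_{k,r}+o(1)\bigr)X+2^{-k^2}(3k^2)^KX .$$
Also $1/V(Q_0)\ll(\log Q_0)^g\ll k^{7g}$. Lemma 3.1 accounts for the irregular $d$, and the theorem follows.\done

\head{Proof of Theorem 1.4.} Given a large $u$, let $k$ be least with $u'=2^{k+2}k^6\ge u$. Then $u'\ll u$, so $S(X,X^{1/u})\subset S(X,X^{1/u'})$ and $V(X^{1/u'})\ll V(X^{1/u})$. Moreover $r_\infty(d)\le r_k(d)$. Theorem 1.5 with $j=r(r-1)/2$ and Lemma 2.1 give the bound $k^{7g}2^{-kr(r-1)/2}$. Finally $k\ll\log u$ and $2^{-k}\ll k^6/u$.\done

\head{Proof of Theorem 1.1.} Take $G=T-a$, with $\Omega_q=\{a\}$ for $q\nmid a$ and $\Omega_q=\emptyset$ for $q\mid a$. For $z=X^{1/u}$ we have $V(z)\ll_au/\log X$, and $S(X,z)$ contains every positive $p+a\le X$ with $p>z$. By Theorem 1.4 with $r=3$, the primes with $r_\infty(p+a)\ge3$ have upper relative density $\ll(\log u)^C/u^2$. Let $u\to\infty$ and use (1.2).\done

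\head{Proof of Theorem 1.2.} Let $\mathcal P$ be the set of primes with no factor of residue degree $1$ in $F$. By Chebotarev's theorem, $\sum_{q\in\mathcal P,\,q\le y}1/q=\kappa\log\log y+O(1)$ for some $\kappa<1$. By Odoni [Odo] (Landau's theorem for $F=\Q(\sqrt{-1})$), the set $\mathcal N_F$ has $\gg X(\log X)^{-\kappa}$ elements up to $X$.

Write $n\in\mathcal N_F$ as $sn'$, where $s$ is composed of primes of $\mathcal P$ and $n'$ has no such factor. Then $s$ is square-full. Fix $s_0>|a|$. Applying Proposition B to $n'$ when $s\le X^{1/2}$, we see that the number of $n\le X$ with $s>s_0$ is
$$\ll s_0^{-1/2}X(\log X)^{-\kappa}+X^{3/4}.$$
For the other $n$, take $\Omega_q=\{a\}$ if $q\in\mathcal P$ and $q>s_0$, and $\Omega_q=\emptyset$ otherwise. Then $n+a$ avoids every $\Omega_q$, and $V(X^{1/u})\ll_{s_0}(u/\log X)^\kappa$. By Theorem 1.4 with $r=2$, the $n\in\mathcal N_F$ with $r_\infty(n+a)\ge2$ have upper relative density
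$$O\bigl(s_0^{-1/2}\bigr)+O_{s_0}\bigl(u^{\kappa-1}(\log u)^C\bigr).$$
Let $u\to\infty$, then $s_0\to\infty$, and use (1.2).\done

\head{Proof of Theorem 1.3.} By [BT1, Theorem 1.1], a CM elliptic curve over $\Q$ with finite $2^\infty$-Selmer group has non-zero central $L$-value. So (i) follows from Theorem 1.2. The first two assertions of (ii) follow from Theorems 1.1 and 1.2 and (OA).

The curve $y^2=x^3-d^2x$ has root number $-1$ exactly when the square-free part of $d$ is $5$, $6$ or $7$ modulo $8$. Write $p-1=2^vb$ with $b$ odd. For $d=p-1$ the condition says that $b\equiv3\pmod4$ if $v$ is odd, and $b\equiv5,7\pmod8$ if $v$ is even. For each $v\ge1$, Dirichlet's theorem shows that $b$ is equidistributed among the odd classes modulo $8$. So the condition holds for a set of primes of density $1/2$, and for almost all of these the rank is $1$.\done

\begin{center}{\large\bf References}\end{center}
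\begin{description}\itemsep0pt
\item[{[BNS]}] L. Babai, N. Nisan and M. Szegedy, Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs, J. Comput. System Sci. 45 (1992), 204--232.
\item[{[BT1]}] A. Burungale and Y. Tian, A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin, Ann. of Math. 203 (2026).
\item[{[BT2]}] A. Burungale and Y. Tian, A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field, arXiv:2611.11566.
\item[{[Co-Wi]}] J. Coates and A. Wiles, On the conjecture of Birch and Swinnerton-Dyer, Invent. Math. 39 (1977), 223--251.
\item[{[Fr-Iw]}] J. Friedlander and H. Iwaniec, Opera de Cribro, AMS Colloq. Publ. 57, 2010.
\item[{[Gol]}] D. Goldfeld, Conjectures on elliptic curves over quadratic fields, Lecture Notes in Math. 751, Springer, 1979, 108--118.
\item[{[Gr-Ta]}] B. Green and T. Tao, The primes contain arbitrarily long arithmetic progressions, Ann. of Math. 167 (2008), 481--547.
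\item[{[Ha-Go]}] J. H{\aa}stad and M. Goldmann, On the power of small-depth threshold circuits, Comput. Complexity 1 (1991), 113--129.
\item[{[HB1]}] D. R. Heath-Brown, The size of Selmer groups for the congruent number problem II, Invent. Math. 118 (1994), 331--370.
\item[{[HB2]}] D. R. Heath-Brown, A mean value estimate for real character sums, Acta Arith. 72 (1995), 235--275.
\item[{[Iw-Ko]}] H. Iwaniec and E. Kowalski, Analytic Number Theory, AMS Colloq. Publ. 53, 2004.
\item[{[Kat]}] I. K\'atai, A remark on a theorem of H. Daboussi, Acta Math. Hungar. 47 (1986), 223--225.
\item[{[Ko-Pa]}] P. Koymans and C. Pagano, On Stevenhagen's conjecture, arXiv:2201.13424.
\item[{[Mon]}] P. Monsky, Generalizing the Birch--Stephens theorem I, Math. Z. 221 (1996), 415--420.
\item[{[OA1]}] OpenAI, Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves, preprint, 2026, github.com/openai/math.
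\item[{[OA2]}] OpenAI, Exact Birch--Swinnerton-Dyer formula from low Selmer corank, preprint, 2026, github.com/openai/math.
\item[{[Odo]}] R. W. K. Odoni, On the norms of algebraic integers, Mathematika 22 (1975), 71--80.
\item[{[Qi-Zh]}] D. Qiu and X. Zhang, $L$-series and their $2$-adic and $3$-adic valuations at $s=1$ attached to CM elliptic curves, arXiv preprint, 2001; published in Acta Arith. 103 (2002), 79--95, and Manuscripta Math. 108 (2002), 385--397.
\item[{[Smi1]}] A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, J. Amer. Math. Soc. (2026); Part I is arXiv:2207.05674.
\item[{[Smi2]}] A. Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture, arXiv:2503.17619.
\item[{[Zhao]}] C. Zhao, A criterion for elliptic curves with lowest $2$-power in $L(1)$, Math. Proc. Cambridge Philos. Soc. 121 (1997), 385--400.
\end{description}

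\end{document}
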